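\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{discussion}{Discussion}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\1}{\mathbb{I}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fg}{\mathfrak{g}}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator*{\esssup}{ess\,sup}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

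\begin{document}

\title[Absolute Continuity of Exit Laws]{On Absolute Continuity of Exit Laws of Diffusions with Different Diffusion Coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{absolute continuity, multidimensional diffusion, perpetual integral, harmonic measure, Hellinger integral, Carleson perturbation, integral test}
\maketitle

\begin{abstract}
For two diffusions with a common diffusion coefficient, absolute continuity is decided by a perpetual integral. For different diffusion coefficients the path laws become singular, but the laws of the exit position need not. We show that the exit laws are equivalent on the event that another perpetual integral converges. Its integrand is the squared local distance between the harmonic functions of the two diffusions, and only local regularity of Harnack type is assumed. For uniformly elliptic operators this extends the perturbation theorem of Fefferman, Kenig and Pipher to arbitrary domains. We deduce entropy and reverse H\"older bounds, an integral test on cones under the capacity density condition, and the stability of the weak-\(A_\infty\) property without quantitative connectivity.
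\end{abstract}

\section{Introduction}

Let \(P\) and \(Q\) be the laws of two diffusions in a domain \(D\subseteq\R^d\), run up to their exit time \(\theta\). Suppose first that they share the diffusion coefficient \(\fa\) and that their drifts differ by \(\fa\fc\). Then \(P\ll Q\) holds exactly when the perpetual integral
\begin{equation}\label{eq:gir}
\int_0^\theta\langle\fc,\fa\fc\rangle(X_s)\,ds
\end{equation}
is \(P\)-a.s. finite, see \cite{BP,CG}. Criens \cite{Cr} identified \eqref{eq:gir} with the explosion time of a time-changed diffusion and derived integral tests from this. These results, like the one-dimensional tests in \cite{CU,MU} and the recent multidimensional criteria in \cite{BX}, depend on Girsanov's theorem and thus on the common diffusion coefficient.

If the diffusion coefficients differ, the quadratic variation tells \(P\) and \(Q\) apart. This singularity comes from the infinitesimal structure of the paths and says nothing about where they go. The question that remains is whether the \emph{exit laws} \(\omega^P\) and \(\omega^Q\), i.e. the laws of \(X_\theta\), are absolutely continuous. It is a multidimensional question, and a delicate one: for a uniformly elliptic operator with continuous coefficients, the exit law from a disc can be singular to that of Brownian motion \cite{CFK,MM}.

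We show that a perpetual integral controls this problem too. To give the idea, let the generators be \(\operatorname{div}(\fa\nabla)\) and \(\operatorname{div}(\tilde\fa\nabla)\) with measurable uniformly elliptic matrices, let \(\delta\) be the distance to \(\partial D\), and set
\[
\varrho(x)\triangleq\esssup_{|y-x|<\delta(x)/2}|\fa(y)-\tilde\fa(y)|,\qquad
I\triangleq\int_0^\theta\frac{\varrho(X_s)^2}{\delta(X_s)^2}\,ds .
\]
Then the following hold in \emph{every} domain in which the exit position is defined, with constants that do not depend on the domain:
\begin{itemize}
\item If \(P_x(I<\infty)=1\), then \(\omega^P_x\ll\omega^Q_x\).
\item The relative entropy of \(\omega^P_x\) with respect to \(\omega^Q_x\) is at most \(C(1+E^P_x[I])\).
\item If \(\sup_xE^P_x[I]<\infty\), the two exit laws are equivalent and both densities satisfy a reverse H\"older inequality.
\end{itemize}
In particular, as in \cite{Cr}, almost sure explosion of a time-changed diffusion implies absolute continuity.

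These statements follow from one inequality for hitting probabilities, Theorem \ref{thm:key}, which holds for any two diffusions with local regularity of Harnack type on a geodesic space. The inequality does not see the coefficients. It only measures how well the harmonic functions of one diffusion are approximated, on balls of unit size, by those of the other. It therefore treats divergence form operators and the martingale problems of \cite{Cr} at once.

We give two further applications. The first is a deterministic integral test which involves neither diffusion. It is valid under the capacity density condition, for instance in all simply connected proper subdomains of the plane. The second shows that in domains with Ahlfors regular boundary the weak-\(A_\infty\) property, which characterizes solvability of the Dirichlet problem in some \(L^p\), survives Carleson perturbations of any size.

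We now compare with earlier work. For smooth or Lipschitz domains, perturbation theorems for exit laws were proved by Fabes, Jerison and Kenig \cite{FJK}, Dahlberg \cite{Da} and R.~Fefferman \cite{Fe}, and in optimal form by Fefferman, Kenig and Pipher \cite{FKP}. They were extended to chord-arc domains in \cite{MPT}, to uniform domains with the capacity density condition in \cite{AHMT,CDMT}, and to a class of degenerate operators in \cite{FP}. For non-divergence operators in Lipschitz domains see \cite{Ri}. These are the results closest to ours. They all need Harnack chains and a thick boundary, which provide doubling, a change of pole formula and estimates for the Green function. For Ahlfors regular boundaries without connectivity, \cite{CHM} proves the stability of a corona decomposition. Ancona \cite{An} compares Green functions in great generality, under a condition on the first power of the perturbation. Exit laws of rapidly oscillating operators are studied in \cite{DGQM}. We know of no earlier result with the quadratic condition in arbitrary domains, nor of one that measures the perturbation through harmonic functions.

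Our proof uses no boundary estimates. It imitates the Hellinger supermartingales behind Kakutani's theorem \cite{Ka}, see \cite[Chapter IV]{JS}. The passage from bounded expectations to reverse H\"older inequalities is modelled on the theory of BMO martingales \cite{Kz}, and the comparison of cones with paths goes back to Brossard \cite{Br}. The new ingredient is a correction term which makes the Hellinger argument work although there is no density process.

Section \ref{sec:main} contains the main results and Section \ref{sec:appl} the applications. The key inequality is proved in Section \ref{sec:proof}. Appendix \ref{app} verifies the assumptions for elliptic operators.

\section{Main Results}\label{sec:main}

Let \((M,\rho)\) be a non-compact geodesic metric space whose closed balls are compact. We write \(B(x,r)\) and \(\bar B(x,r)\) for open and closed balls. Let \(X\) be the coordinate process on the continuous paths \(\R_+\to M\), and set
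\[
T(S)\triangleq\inf(t\ge0\colon X_t\in S),\qquad \tau(x,r)\triangleq T(M\setminus B(x,r)).
\]
The following standing assumptions are in force.

\begin{enumerate}
\item[(S1)] \(P=(P_x)_{x\in M}\) and \(Q=(Q_x)_{x\in M}\) are Borel strong Markov families on this path space.
\end{enumerate}

A bounded Borel function \(u\) on a ball \(U\) is called \emph{\(P\)-harmonic} if \(u(x)=E^P_x[u(X_{T(M\setminus V)})]\) for all open \(V\) with \(\overline V\subset U\) and all \(x\in V\). By the strong Markov property, the exit time may then be replaced by any smaller stopping time.

\begin{enumerate}
\item[(S2)] For all \(s>0\) and \(0<r<R\le10\) there is a \(c>0\) such that \(P\) has the following properties for all \(x\in M\), and so does \(Q\):
\begin{enumerate}
\item[(a)] \(\inf_{B(x,r)}u\ge c\sup_{B(x,r)}u\) for every \(P\)-harmonic \(u\ge0\) on \(B(x,R)\).
\item[(b)] \(P_x(T(B(y,s))<\tau(x,R))\ge c\) for all \(y\in\bar B(x,r)\).
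\item[(c)] \(E^P_y[\tau(x,R)]\le1/c\) for all \(y\in B(x,R)\).
\end{enumerate}
Moreover, \(\sup_x(P_x+Q_x)(\tau(x,\frac18)\le t)\to0\) as \(t\to0\).
\end{enumerate}

The conditions on exit times only normalize the clock. In the applications they are achieved by a time change. A constant is called \emph{structural} if it depends only on the constants and the rate of convergence in (S2).

\begin{definition}\label{def:disc}
A function \(\fe\colon M\to[0,1]\) is a \emph{discrepancy bound} if the following holds for all \(x\in M\). For every function \(u\) that is harmonic on \(B(x,3)\) for one of the two diffusions, there is a function \(w\) that is harmonic on \(B(x,2)\) for the other one such that
\[
\sup_{B(x,2)}|u-w|\le\fe(x)\osc_{B(x,3)}u .
\]
\end{definition}

The constant \(1\) is always a discrepancy bound. We fix a discrepancy bound \(\fe\) and set
\[
\ff(x)\triangleq\sup_{y\in B(x,1)}\fe(y)^2,\qquad A_t\triangleq\int_0^t\ff(X_s)\,ds,\quad t\in[0,\infty].
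\]
The function \(\ff\) is lower semicontinuous. For \(S\subseteq M\) let \(S^+\triangleq\{y\colon\rho(y,S)\le1\}\). The next theorem is the basis of this article. We prove it in Section \ref{sec:proof}.

\begin{theorem}\label{thm:key}
For every \(\alpha\in(0,1)\) there are constants \(\Lambda,C\ge1\) and \(\gamma\in(0,1]\), depending only on \(\alpha\) and \textup{(S2)}, such that for all \(x\in M\) and all non-empty closed \(S\subseteq M\)
\begin{equation}\label{eq:key}
E^P_x\big[e^{-\Lambda A_{T(S)}};\,T(S)<\infty\big]\le C\,\Big(E^Q_x\big[e^{-\gamma A_{T(S^+)}};\,T(S^+)<\infty\big]\Big)^{\alpha}.
\end{equation}
\end{theorem}

As the assumptions are symmetric, \(P\) and \(Q\) may be interchanged. To speak of exit laws we need a boundary.

\begin{enumerate}
\item[(S3)] \(M\) is dense in a compact metric space \(\overline M\), and \(\partial M\triangleq\overline M\setminus M\). If \(x_n\to\xi\in\partial M\) and \(\rho(x_n,y_n)\le1\), then \(y_n\to\xi\). Under all \(P_x\) and \(Q_x\), the path a.s. converges to a point \(X_\infty\in\partial M\).
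\end{enumerate}

We denote the laws of \(X_\infty\) by \(\omega^P_x\) and \(\omega^Q_x\), and relative entropy by \(\mathcal H\).

\begin{theorem}\label{thm:main}
\begin{enumerate}
\item[\textup{(i)}] With the constants of Theorem \ref{thm:key}, for all Borel sets \(F\subseteq\partial M\)
\begin{equation}\label{eq:bd}
E^P_x\big[e^{-\Lambda A_\infty};\,X_\infty\in F\big]\le C\,\Big(E^Q_x\big[e^{-\gamma A_\infty};\,X_\infty\in F\big]\Big)^{\alpha}.
\end{equation}
The measures \(P_x(X_\infty\in\cdot\,,A_\infty<\infty)\) and \(Q_x(X_\infty\in\cdot\,,A_\infty<\infty)\) are equivalent. In particular, \(P_x(A_\infty<\infty)=1\) implies \(\omega^P_x\ll\omega^Q_x\).
\item[\textup{(ii)}] \(\mathcal H(\omega^P_x\,|\,\omega^Q_x)\le C(1+E^P_x[A_\infty])\) with a structural constant \(C\).
\item[\textup{(iii)}] If \(K\triangleq\sup_xE^P_x[A_\infty]<\infty\), then \(\sup_xE^Q_x[A_\infty]<\infty\), and there are \(\beta\in(0,1)\) and \(C\), depending only on \(K\) and \textup{(S2)}, such that for all \(x\) and \(F\)
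\begin{equation}\label{eq:ainf}
\omega^P_x(F)\le C\,\omega^Q_x(F)^\beta,\qquad \omega^Q_x(F)\le C\,\omega^P_x(F)^\beta .
\end{equation}
Every \(\beta<1\) is admissible once \(K\) is small enough.
\end{enumerate}
\end{theorem}

\begin{proof}
(i) By inner regularity it suffices to prove \eqref{eq:bd} for compact \(F\ne\emptyset\). Let \(S_n\) be the set of points of \(M\) within distance \(1/n\) of \(F\) in \(\overline M\). On \(\{X_\infty\in F\}\) we have \(T(S_n)<\infty\). Hence the left side of \eqref{eq:key} for \(S_n\) dominates the left side of \eqref{eq:bd}. By (S3), all accumulation points of a sequence \(y_n\in S_n^+\) lie in \(F\). Thus, if the increasing times \(T(S_n^+)\) are all finite, they tend to infinity and \(X_\infty\in F\). Dominated convergence gives \eqref{eq:bd}. The other claims follow by interchanging \(P\) and \(Q\).

(ii) We may assume \(E^P_x[A_\infty]<\infty\), so that \(k\triangleq d\omega^P_x/d\omega^Q_x\) exists. Since \(\omega^Q_x(k>t)\le1/t\), inequality \eqref{eq:bd} with \(\alpha=\frac12\) gives \(E^P_x[e^{-\Lambda A_\infty};k(X_\infty)>t]\le Ct^{-1/2}\). Integrating in \(t\), we get
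\[
E^P_x\big[e^{-\Lambda A_\infty}(k(X_\infty)\vee1)^{1/4}\big]\le C .
\]
By Jensen's inequality, \(\frac14E^P_x[\log(k(X_\infty)\vee1)]\le\log C+\Lambda E^P_x[A_\infty]\).

(iii) We may assume \(K>0\). The Markov property gives \(E^P_x[A_\infty^n]\le n!K^n\) and hence \(E^P_x[e^{A_\infty/(2K)}]\le2\) (Khasminskii's lemma). With \(p\triangleq1+2K\Lambda\), H\"older's inequality and \eqref{eq:bd} yield
\begin{equation}\label{eq:hol}
\omega^P_x(F)\le E^P_x\big[e^{-\Lambda A_\infty};X_\infty\in F\big]^{1/p}\,E^P_x\big[e^{\Lambda A_\infty/(p-1)}\big]^{1-1/p}\le2C\,\omega^Q_x(F)^{\alpha/p}.
\end{equation}
Next, \eqref{eq:bd} with \(F=\partial M\) and Jensen's inequality give \(E^Q_x[e^{-\gamma A_\infty}]\ge(e^{-\Lambda K}/C)^{1/\alpha}\). So there are \(t,c>0\), depending only on \(K\) and (S2), with \(Q_x(A_\infty\le t)\ge c\) for all \(x\). By the strong Markov property, \(Q_x(A_\infty>nt)\le(1-c)^n\). Hence \(K'\triangleq\sup_xE^Q_x[A_\infty]\le t/c\), and \eqref{eq:hol} also applies with \(P\) and \(Q\) interchanged.

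For the last claim it suffices, in view of the exponent \(\alpha/p\), to show that \(K'\le CK\) for small \(K\). Since \(\ff\ge\fe(x)^2\) on \(B(x,1)\), (S2) gives \(\fe^2\le C_0K\) with a structural \(C_0\). If \(C_0K\le1\), then \(\fe/\sqrt{C_0K}\) is again a discrepancy bound, and for it \(K\) is replaced by \(1/C_0\). Applying the previous paragraph to this bound gives \(K'\le CK\).
\end{proof}

\begin{remark}
The first inequality in \eqref{eq:ainf} implies \(\omega^Q_x(k>t)\le Ct^{-1/(1-\beta)}\) for the density \(k\). Thus \(\int k^p\,d\omega^Q_x\) is bounded uniformly in \(x\) for \(1\le p<1/(1-\beta)\). The same holds for the other density. These are the reverse H\"older inequalities mentioned in the introduction.
\end{remark}

\begin{remark}
Unlike the criterion \eqref{eq:gir} for path laws, the condition \(A_\infty<\infty\) is not necessary, as a one-point boundary shows. However, the square in the definition of \(\ff\) cannot be replaced by a higher power, even in a half-plane. This follows from the examples in \cite{FJK,FKP}.
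\end{remark}

\section{Three Applications}\label{sec:appl}

Let \(D\subsetneq\R^d\) be a domain and \(\delta\triangleq\dist(\cdot,\partial D)\). Euclidean balls are denoted by \(\B(x,r)\). We consider two classes of generators on \(D\). In both, \(\fa\) is Borel with \(\langle\xi,\fa\xi\rangle\ge\nu|\xi|^2\) and \(|\fa|\le1/\nu\) for some \(\nu>0\).
\begin{enumerate}
\item[(D)] \(L=\operatorname{div}(\fa\nabla)\), where \(\fa\) need not be symmetric. Here we put \(\fb\triangleq0\).
\item[(N)] \(L=\frac12\operatorname{tr}(\fa\nabla^2)+\langle\fb,\nabla\rangle\), where \(\fb\) is Borel with \(|\fb|\le1/(\nu\delta)\), \(\fa\) is symmetric, and \(|\fa(x)-\fa(y)|\le\varpi(|x-y|/\delta(x))\) for a modulus of continuity \(\varpi\).
\end{enumerate}
Let \(P\) and \(Q\) be the diffusions of two operators \(L,\tilde L\) from the same class, with coefficients \((\fa,\fb)\) and \((\tilde\fa,\tilde\fb)\) and with lifetime \(\theta\). We assume that under both the limit \(X_\theta\triangleq\lim_{t\nearrow\theta}X_t\) exists a.s. in \(\partial D\cup\{\infty\}\). In class (D) this is automatic if \(D\) is bounded or \(d\ge3\). Let \(\omega^P_x,\omega^Q_x\) be the laws of \(X_\theta\), and set
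\[
\fd\triangleq|\fa-\tilde\fa|+\delta|\fb-\tilde\fb|,\qquad
\varrho(x)\triangleq\esssup_{\B(x,\delta(x)/2)}\fd,\qquad
I\triangleq\int_0^\theta\frac{\varrho(X_s)^2}{\delta(X_s)^2}\,ds .
\]

We equip \(M=D\) with the length metric \(\rho\) of \(100\,|dx|/\delta(x)\) and run both diffusions with the clock \(\int\delta(X_s)^{-2}ds\). By Appendix \ref{app}, (S1) -- (S3) hold, and there is a discrepancy bound with
\begin{equation}\label{eq:frho}
\sup_{B(z,1)}\ff\le C\inf_{B(z,1)}\varrho^2,\qquad z\in D .
\end{equation}
All constants depend only on \(d,\nu\) and, in class (N), on \(\varpi\). In the original clock,
\[
A_\infty=\int_0^\theta(\ff\delta^{-2})(X_s)\,ds\le CI .
\]

\subsection{A Perturbation Theorem in Arbitrary Domains}
Let \(G_P(x,dy)\) be the expected occupation measure of \(P_x\). Theorem \ref{thm:main} gives the following, with constants independent of \(D\).

\begin{corollary}\label{cor:dom}
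\begin{enumerate}
\item[\textup{(i)}] \(P_x(X_\theta\in\cdot\,,I<\infty)\ll\omega^Q_x\). In particular, \(\omega^P_x\ll\omega^Q_x\) if \(P_x(I<\infty)=1\).
\item[\textup{(ii)}] \(\mathcal H(\omega^P_x\,|\,\omega^Q_x)\le C\big(1+\int_D\varrho(y)^2\delta(y)^{-2}\,G_P(x,dy)\big)\).
\item[\textup{(iii)}] If the integral in \textup{(ii)} is bounded in \(x\), then \eqref{eq:ainf} holds. Every \(\beta<1\) is admissible if the bound is small enough.
\end{enumerate}
\end{corollary}

Let \(\fg\ge\varrho^2\delta^{-2}\) be Borel and locally bounded away from zero and infinity. The time change of \(P\) with generator \(\fg^{-1}L\) has lifetime \(\int_0^\theta\fg(X_s)\,ds\ge I\). Hence we obtain a counterpart of the explosion criterion in \cite{Cr}.

\begin{corollary}
If the diffusion with generator \(\fg^{-1}L\), started at \(x\), has a.s. finite lifetime in \(D\), then \(\omega^P_x\ll\omega^Q_x\).
\end{corollary}

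\begin{remark}
Closeness of the coefficients is only one way to obtain a discrepancy bound. Definition \ref{def:disc} asks for uniform closeness of solutions, which is also what interior homogenization estimates provide. Theorem \ref{thm:main} turns any such estimate into a criterion for absolute continuity.
\end{remark}

\subsection{An Integral Test on Cones}
For the rest of this section let \(d\ge2\) and let both operators be in class (D). We assume the \emph{capacity density condition}: for some \(c>0\), all \(\xi\in\partial D\) and all \(0<r<\diam D\),
\[
\operatorname{cap}\big(\overline{\B}(\xi,r)\setminus D,\ \B(\xi,2r)\big)\ge c\operatorname{cap}\big(\overline{\B}(\xi,r),\ \B(\xi,2r)\big).
\]
Constants may now depend on this \(c\). The condition bounds the capacitary potential of \(\overline\B(\xi,r)\setminus D\) in \(\B(\xi,2r)\) from below on \(\B(\xi,r)\), see \cite[Chapter 6]{HKM}. The mean exit time from a ball of radius \(r\) is at most \(Cr^2\). Thus, for some \(c'>0\) and all \(x\in D\),
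\begin{equation}\label{eq:ue}
P_x\Big(\theta\le\delta(x)^2/c',\ \sup_{t<\theta}|X_t-x|\le3\delta(x)\Big)\ge c' .
\end{equation}
Since \(\delta\) is \(1\)-Lipschitz, iterating \eqref{eq:ue} along geometrically growing radii gives
\begin{equation}\label{eq:tail}
\lim_{N\to\infty}\ \sup_{x\in D}P_x\Big(\sup_{t<\theta}|X_t-x|>N\delta(x)\Big)=0 .
\end{equation}
The same holds for \(Q\). For \(\xi\in\partial D\) set
\[
\mathcal S_{N,r}(\xi)\triangleq\int_{\{y\in D\colon|y-\xi|<N\delta(y),\ \delta(y)<r\}}\frac{\varrho(y)^2}{\delta(y)^d}\,dy .
\]

\begin{lemma}\label{lem:cone}
For \(\kappa\in(0,1)\) there are constants \(N(\kappa)\) and \(C_\kappa\) such that for all Borel sets \(F\subseteq\partial D\), all \(r>0\) and \(x\in D\), with \(u(y)\triangleq\omega^P_y(F)\),
\[
E^P_x\Big[\int_0^\theta\big(\ff\delta^{-2}\1_{\{u\ge\kappa,\ \delta<r\}}\big)(X_s)\,ds\Big]\le C_\kappa\sup_F\mathcal S_{N(\kappa),2r}.
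\]
\end{lemma}

\begin{proof}
Take a maximal subset of \(D\) whose points have mutual \(\rho\)-distances at least \(1\). Let \(\mathcal N\) consist of those of its points \(z\) for which \(B(z,1)\) meets \(\{u\ge\kappa,\delta<r\}\). For \(z\in\mathcal N\), the Harnack inequality gives \(u\ge c\kappa\) on \(\bar B(z,1)\). Set
\[
F_z\triangleq F\cap\B(z,N\delta(z)/2).
\]
By \eqref{eq:tail} we can choose \(N=N(\kappa)\ge1\) such that \(\omega^P_y(F_z)\ge c\kappa/2\) for all \(y\in\bar B(z,1)\). The strong Markov property shows that \(\bar B(z,1)\) is hit with probability at most \(C_\kappa\omega^P_x(F_z)\). Once it is hit, the expected time spent in it is at most \(C\delta(z)^2\), by \eqref{eq:ue}. So the expectation in the lemma is at most
\[
C_\kappa\sum_{z\in\mathcal N}\omega^P_x(F_z)\sup_{B(z,1)}\ff\le C_\kappa\sup_{\xi\in F}\ \sum_{z\in\mathcal N\colon\xi\in F_z}\ \sup_{B(z,1)}\ff .
\]
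The balls \(B(z,\frac12)\) in the last sum are disjoint and lie in the domain of integration of \(\mathcal S_{N,2r}(\xi)\). Each has \(\delta^{-d}dy\)-measure at least \(c\). The claim follows from \eqref{eq:frho}.
\end{proof}

\begin{corollary}\label{cor:cone}
Let \(N=N(\frac12)\). For every \(x\in D\), the measures \(\omega^P_x\) and \(\omega^Q_x\) are equivalent on the set \(\{\xi\in\partial D\colon\mathcal S_{N,1}(\xi)<\infty\}\). In particular, they are equivalent if \(\varrho\le\eta(\delta)\) for an increasing function \(\eta\) with
\[
\int_0^1\eta(t)^2\,\frac{dt}{t}<\infty .
\]
\end{corollary}

\begin{proof}
Let \(F\triangleq\{\mathcal S_{N,1}\le n\}\) and \(u(y)\triangleq\omega^P_y(F)\). On \(\{X_\theta\in F\}\) we have a.s. \(u(X_t)\to1\) and \(\delta(X_t)\to0\) as \(t\nearrow\theta\). The path therefore eventually stays in \(\{u\ge\frac12,\delta<\frac12\}\), and Lemma \ref{lem:cone} shows that \(A_\infty<\infty\) a.s. on this event. The same holds under \(Q\). Now apply Theorem \ref{thm:main}\,(i) and let \(n\to\infty\).

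For the last claim, the part of the cone where \(t\le\delta<2t\) has volume at most \(C(Nt)^d\). Hence \(\mathcal S_{N,1}\) is bounded.
\end{proof}

In uniform domains, a criterion of this kind is due to \cite{CDMT}. Corollary \ref{cor:cone} needs no Harnack chains. It applies, for example, to every simply connected domain \(D\subsetneq\R^2\).

\subsection{Stability of the Weak-\(A_\infty\) Property}
Let \(\sigma\) be the \((d-1)\)-dimensional Hausdorff measure on \(\partial D\). Assume that \(\partial D\) is \emph{Ahlfors regular}, i.e. that \(\sigma(\B(\xi,r))\) is comparable to \(r^{d-1}\) for \(\xi\in\partial D\) and \(0<r<\diam D\). This implies the capacity density condition. Set \(\Delta_x\triangleq\partial D\cap\B(x,10\delta(x))\). We say that \(P\) has property (W) if there are \(\eta,\kappa\in(0,1)\) such that for all \(x\in D\) and all Borel sets \(F\subseteq\Delta_x\)
\[
\sigma(\Delta_x\setminus F)\le\eta\,\sigma(\Delta_x)\quad\Longrightarrow\quad\omega^P_x(F)\ge\kappa .
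\]
This is the Bennewitz--Lewis form of the weak-\(A_\infty\) property. For \(d\ge3\) it is equivalent to solvability of the Dirichlet problem for \(L\) with data in \(L^p(\sigma)\) for some \(p<\infty\), see \cite{BL,Ho,HL}. We do not use this equivalence in the proof.

\begin{corollary}\label{cor:weak}
Suppose that
\begin{equation}\label{eq:carl}
\sup_{\xi\in\partial D,\ r>0}\ \frac1{r^{d-1}}\int_{D\cap\B(\xi,r)}\frac{\varrho(y)^2}{\delta(y)}\,dy<\infty .
\end{equation}
Then \(P\) has property \textup{(W)} if and only if \(Q\) has.
\end{corollary}

\begin{proof}
Let \(P\) have (W) with constants \(\eta,\kappa\). Take \(x\in D\) and \(F\subseteq\Delta_x\) with \(\sigma(\Delta_x\setminus F)\le\frac\eta2\sigma(\Delta_x)\). None of the constants below depends on \(x\) or \(F\).

Let \(N\triangleq N(\kappa/4)\). By \eqref{eq:tail} there is an \(m\) such that the path leaves \(\{\delta<r\}\), where \(r\triangleq m\delta(x)\), with \(P_x\)-probability at most \(\kappa/4\). Since \(\sigma(\B(y,N\delta(y)))\le C\delta(y)^{d-1}\), Fubini's theorem and \eqref{eq:carl} give
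\[
\int_{\Delta_x}\mathcal S_{N,2r}\,d\sigma\le C\delta(x)^{d-1}\le C\sigma(\Delta_x).
\]
So for a large constant \(K_1\), the set \(F'\triangleq F\cap\{\mathcal S_{N,2r}\le K_1\}\) satisfies \(\sigma(\Delta_x\setminus F')\le\eta\sigma(\Delta_x)\). Thus \(u(x)\ge\kappa\), where \(u(y)\triangleq\omega^P_y(F')\).

By the strong Markov property, the probability that the path hits \(\{u\le\kappa/4\}\) and ends in \(F'\) is at most \(\kappa/4\). By Lemma \ref{lem:cone} and Markov's inequality, there is a \(K_2\) such that the integral of \(\ff\delta^{-2}\) over the time spent in \(\{u\ge\kappa/4,\delta<r\}\) exceeds \(K_2\) with probability at most \(\kappa/4\). Removing the three exceptional events, we get
\[
P_x(X_\theta\in F',\ A_\infty\le K_2)\ge\kappa/4 .
\]
Now \eqref{eq:bd} with \(\alpha=\frac12\) yields \(\omega^Q_x(F)\ge(\kappa e^{-\Lambda K_2}/(4C))^2\). Thus \(Q\) has (W). The converse follows by symmetry.
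\end{proof}

\section{Proof of Theorem \ref{thm:key}}\label{sec:proof}

Fix \(\alpha\in(0,1)\) and a non-empty closed set \(S\). For \(\gamma\in(0,1]\), to be chosen below, define
\[
v(x)\triangleq E^Q_x\big[e^{-\gamma A_{T(S^+)}};\,T(S^+)<\infty\big].
\]
In this section \(c\) and \(C\) denote positive constants which may change from line to line. They depend only on \(\alpha\) and (S2), and in particular not on \(\gamma\), \(S\) or \(\fe\).

\begin{discussion}
We want \(v^\alpha e^{-\Lambda A}\) to behave like a \(P\)-supermartingale. In one step of \(P\), the concavity of \(t\mapsto t^\alpha\) gains the squared oscillation of \(\log v\). The failure of \(v\) to be \(P\)-harmonic costs \(\fe\) times this oscillation. Young's inequality would leave a net cost of order \(\fe^2\), which the factor \(e^{-\Lambda A}\) pays for.

The difficulty is that the cost involves the oscillation on a large ball, while the gain only controls it on a small one. We therefore add a correction term \(q\) which records the largest oscillation anywhere, discounted exponentially with the distance. If that oscillation is close by, concavity gains a multiple of \(q\). If it is far away, the diffusion moves towards it with positive probability, and \(q\) increases in the mean.
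\end{discussion}

Suppose that \(\rho(x,S)>5\), so that \(\bar B(x,4)\) is disjoint from \(S^+\). The function
\[
u_x(y)\triangleq E^Q_y[v(X_{\tau(x,4)})]
\]
is \(Q\)-harmonic on \(B(x,4)\), while \(v(y)=E^Q_y[e^{-\gamma A_{\tau(x,4)}}v(X_{\tau(x,4)})]\). By (S2)(c),
\begin{equation}\label{eq:uv}
0\le u_x-v\le C\gamma\,\sup_{B(x,4)}\ff\ \sup_{\bar B(x,4)}v\qquad\text{on }B(x,4).
\end{equation}

\begin{lemma}\label{lem:harn}
There is a structural \(\gamma_0>0\) such that the following hold for \(\gamma\le\gamma_0\):
\begin{enumerate}
\item[\textup{(i)}] \(v(x)\ge c\) if \(\rho(x,S)\le6\).
\item[\textup{(ii)}] \(v>0\), and \(|\log v(x)-\log v(y)|\le C(1+\rho(x,y))\) for all \(x,y\in M\).
\end{enumerate}
\end{lemma}

\begin{proof}
If \(\rho(x,S)\le6\), then (S2)(b) gives \(Q_x(T(S^+)<\tau(x,7))\ge c\). By (S2)(c) and Markov's inequality, \(Q_x(T(S^+)\le C)\ge c/2\). As \(\gamma\ff\le1\), this proves (i).

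Next, there is a \(c_0\in(0,1)\) such that for all \(z,z'\) with \(\rho(z,z')\le1\)
\begin{equation}\label{eq:weakh}
v(z')\ge c_0v(z)-C\gamma\sup_{\bar B(z,4)}v .
\end{equation}
If \(\rho(z,S)\le5\), this follows from (i) and \(v\le1\). Otherwise it follows from \eqref{eq:uv} and the Harnack inequality for \(u_z\).

Fix \(x\), define \(\mu>0\) by \(c_0e^\mu=8\), and set
\[
m\triangleq\sup_ze^{-\mu\rho(x,z)}v(z)\in(0,1].
\]
Choose \(z\) with \(e^{-\mu\rho(x,z)}v(z)>m/2\). Then \(\sup_{\bar B(z,4)}v\le2e^{4\mu}v(z)\). For small \(\gamma\), \eqref{eq:weakh} therefore gives \(v(z')\ge c_0v(z)/2\) whenever \(\rho(z,z')\le1\).

If \(\rho(x,z)\ge1\), take \(z'\) one unit closer to \(x\) on a geodesic. Then \(e^{-\mu\rho(x,z')}v(z')>2m\), which is impossible. Hence \(\rho(x,z)<1\), and \(z'=x\) gives \(v(x)\ge c_0m/4\). Thus \(v(y)\le Ce^{\mu\rho(x,y)}v(x)\) for all \(y\), which proves (ii).
\end{proof}

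From now on let \(\gamma\le\gamma_0\) and \(h\triangleq\log v\). By (S2)(b) there is a structural \(p>0\) with
\[
P_x\big(T(\bar B(y,\tfrac18))<\tau(x,1)\big)\ge p\qquad\text{whenever }\rho(x,y)=\tfrac14 .
\]
Define \(\lambda>0\) by \(pe^{\lambda/8}=4\), and set
\[
m(y)\triangleq\max\Big(\osc_{B(y,1/4)}h,\ \fe(y)\Big)^2,\qquad
q(x)\triangleq\sup_{y\in M}e^{-\lambda\rho(x,y)}m(y).
\]
By Lemma \ref{lem:harn} we have \(q\le C\). Moreover, \(q(y)\le e^{\lambda\rho(x,y)}q(x)\), so \(q\) is continuous. Cutting geodesics into pieces of length at most \(\frac15\), we see that
\begin{equation}\label{eq:loc}
\osc_{\bar B(x,4)}h\le C\sqrt{q(x)},\qquad\sup_{B(x,4)}\ff\le Cq(x).
\end{equation}

\begin{lemma}\label{lem:step}
There are \(\kappa\in(0,1]\), \(\gamma\in(0,\gamma_0]\) and \(\Lambda\ge1\), depending only on \(\alpha\) and \textup{(S2)}, such that \(\Phi\triangleq v^\alpha e^{-\kappa q}\) has the following property. For every \(x\) with \(\rho(x,S)>5\) there is a stopping time \(\tau\) with \(\tau(x,\frac18)\le\tau\le\tau(x,1)\) \(P_x\)-a.s. and
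\[
E^P_x\big[e^{-\Lambda A_\tau}\Phi(X_\tau)\big]\le\Phi(x).
\]
\end{lemma}

\begin{proof}
The constants \(c,C\) do not depend on \(\kappa\) or \(\Lambda\) either. Fix \(x\) and write
\[
V\triangleq\frac{v}{v(x)},\qquad q_0\triangleq q(x),\qquad f\triangleq\inf_{B(x,1/8)}\ff,\qquad\eta\triangleq\sqrt{fq_0}+\gamma q_0 .
\]
By the definition of \(\ff\), we have \(\fe^2\le f\) on \(B(x,\frac12)\). By Lemma \ref{lem:harn}, \(c\le V\le C\) on \(\bar B(x,4)\).

\emph{Step 1: \(V\) is almost \(P\)-harmonic.}
The function \(u\triangleq u_x/v(x)\) is an average of values of \(V\) on \(\bar B(x,4)\). So \eqref{eq:loc} gives \(\osc_{B(x,3)}u\le C\sqrt{q_0}\). By \eqref{eq:uv} and \eqref{eq:loc}, \(|u-V|\le C\gamma q_0\) on \(B(x,4)\). Definition \ref{def:disc} now provides a \(P\)-harmonic \(w\) with \(|V-w|\le C\eta\) on \(B(x,2)\). Consequently, for all \(z\in B(x,1)\) and all stopping times \(\tau\le\tau(x,1)\),
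\begin{equation}\label{eq:alm}
\big|E^P_z[V(X_\tau)]-V(z)\big|\le C\eta .
\end{equation}

\emph{Step 2: The choice of \(\tau\).}
Take \(y\) with \(e^{-\lambda\rho(x,y)}m(y)\ge q_0/2\). If \(\rho(x,y)\le\frac14\), let \(\tau\triangleq\tau(x,1)\). Otherwise, let \(y'\) be the point at distance \(\frac14\) from \(x\) on a geodesic from \(x\) to \(y\), and let
\[
\tau\triangleq\tau(x,1)\wedge T(\bar B(y',\tfrac18)).
\]
In both cases \(\tau(x,\frac18)\le\tau\le\tau(x,1)\). Set
\[
\Delta\triangleq\log V(X_\tau),\qquad\zeta\triangleq q(X_\tau)-q_0,\qquad s\triangleq E^P_x[\Delta^2].
\]
Then \(|\Delta|\le C\) and \(|\zeta|\le Cq_0\). We claim that for all sufficiently small \(\gamma\)
\begin{equation}\label{eq:gain}
E^P_x[\zeta]\ge q_0-C(s+f).
\end{equation}

Suppose that \(\rho(x,y)>\frac14\). With probability at least \(p\) we have \(\rho(X_\tau,y)\le\rho(x,y)-\frac18\), and then \(q(X_\tau)\ge e^{\lambda/8}q_0/2\). Hence \(E^P_x[q(X_\tau)]\ge2q_0\), which gives \eqref{eq:gain}.

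Suppose that \(\rho(x,y)\le\frac14\). Since \(\zeta\ge-q_0\), it suffices to prove \(q_0\le C(s+f)\). We have \(m(y)\ge q_0/2\). If \(m(y)=\fe(y)^2\), then \(q_0\le2f\). If not, then \(\osc_{B(x,1/2)}h\ge\sqrt{q_0/2}\). The function \(z\mapsto E^P_z[|V(X_\tau)-1|]\) is non-negative and \(P\)-harmonic on \(B(x,1)\). By \eqref{eq:alm} and the Harnack inequality, for \(z\in B(x,\frac12)\),
\[
|V(z)-1|\le E^P_z\big[|V(X_\tau)-1|\big]+C\eta\le CE^P_x\big[|e^\Delta-1|\big]+C\eta\le C(\sqrt s+\eta).
\]
Using \(q_0\le C\), we conclude that
\[
q_0\le C(s+\eta^2)\le C(s+f)+C\gamma^2q_0 .
\]
For small \(\gamma\) the last term can be absorbed, and \eqref{eq:gain} follows.

\emph{Step 3: The gain from concavity.}
Set \(Z\triangleq\Phi(X_\tau)/\Phi(x)=e^{\alpha\Delta-\kappa\zeta}\). As \(\Delta\) is bounded and \(0<\alpha<1\), there is a \(c_1>0\) with
\[
e^{\alpha\Delta}\le1+\alpha(e^\Delta-1)-2c_1\Delta^2 .
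\]
Expanding \(e^{-\kappa\zeta}\), and using \(|\zeta|\le Cq_0\le C\) and Young's inequality, we obtain
\begin{align*}
Z&\le e^{\alpha\Delta}-\kappa\zeta+C\kappa q_0|\Delta|+C\kappa^2q_0^2\\
&\le1+\alpha(e^\Delta-1)-c_1\Delta^2-\kappa\zeta+C\kappa^2q_0 .
\end{align*}
We take expectations and use \eqref{eq:alm} with \(z=x\) and \eqref{eq:gain}. For some constant \(C_1\),
\[
E^P_x[Z]\le1+C_1\sqrt{fq_0}+C_1\kappa f-(c_1-C_1\kappa)s-(\kappa-C_1\kappa^2-C_1\gamma)q_0 .
\]
Fix \(\kappa\in(0,1]\) with \(C_1\kappa\le\min(c_1,\frac14)\). Then fix \(\gamma\le\gamma_0\), small enough for Step 2, with \(C_1\gamma\le\kappa/4\). Since \(C_1\sqrt{fq_0}\le\frac\kappa2q_0+C_1^2f/(2\kappa)\), we arrive at
\begin{equation}\label{eq:Z}
E^P_x[Z]\le1+C_2f ,
\end{equation}
where \(C_2\) depends only on \(\alpha\) and (S2).

\emph{Step 4: The choice of \(\Lambda\).}
We have \(1/C_3\le Z\le C_3\) for a constant \(C_3\ge1\). By (S2) there is a \(t_0>0\), independent of \(x\), with \(P_x(\tau(x,\frac18)\le t_0)\le1/(2C_3)\). Outside this event, \(\Lambda A_\tau\ge\ell\triangleq\Lambda t_0f\). If \(\ell\ge\log(2C_3)\), then
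\[
E^P_x\big[e^{-\Lambda A_\tau}Z\big]\le C_3\Big(\frac1{2C_3}+e^{-\ell}\Big)\le1 .
\]
If \(\ell<\log(2C_3)\), then \(1-e^{-\ell}\ge\ell/(2C_3)\), and \eqref{eq:Z} gives
\[
E^P_x\big[e^{-\Lambda A_\tau}Z\big]=E^P_x[Z]-E^P_x\big[(1-e^{-\Lambda A_\tau})Z\big]\le1+C_2f-\frac{\Lambda t_0f}{4C_3^2}.
\]
The lemma follows with \(\Lambda\triangleq\max(1,4C_2C_3^2/t_0)\).
\end{proof}

We finish with a maximum principle. For \(\varepsilon>0\) set
\[
g(x)\triangleq E^P_x\big[e^{-\Lambda A_{T(S)}-\varepsilon T(S)};\,T(S)<\infty\big].
\]
By Lemma \ref{lem:harn}\,(i) and \(q\le C\), there is a constant \(C_4\) with \(C_4\Phi\ge1\ge g\) on \(\{\rho(\cdot,S)\le5\}\). Let \(H\triangleq\sup_M(g-C_4\Phi)^+\le1\).

If \(\rho(x,S)>5\), the stopping time \(\tau\) from Lemma \ref{lem:step} is smaller than \(T(S)\). The strong Markov property and Lemma \ref{lem:step} yield
\[
(g-C_4\Phi)(x)\le E^P_x\big[e^{-\Lambda A_\tau-\varepsilon\tau}(g-C_4\Phi)(X_\tau)\big]\le H\,E^P_x\big[e^{-\varepsilon\tau(x,1/8)}\big]\le H\,\frac{1+e^{-\varepsilon t_0}}2 .
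\]
Taking the supremum over \(x\) shows that \(H=0\). Therefore \(g\le C_4\Phi\le C_4v^\alpha\). Letting \(\varepsilon\searrow0\) proves \eqref{eq:key}. \qed

\appendix
\section{The Standing Assumptions for Elliptic Operators}\label{app}

We work in the setting of Section \ref{sec:appl} and recall some classical facts. In class (D) we extend \(\fa\) by the identity outside \(D\). The diffusion is constructed from the fundamental solution, which satisfies two-sided Gaussian bounds, see \cite{FS,St}. In class (N) it is the unique solution to the martingale problem on \(D\), see \cite[Section 1.13]{Pi}. Its bounded harmonic functions are the bounded continuous solutions of \(Lu=0\). These are understood in \(W^{1,2}_{\rm loc}\) in class (D) and in \(W^{2,d}_{\rm loc}\) in class (N).

\begin{proposition}
The time-changed diffusions satisfy \textup{(S1) -- (S3)}, with constants depending only on \(d\), \(\nu\) and \(\varpi\). Here \(\overline M\) is the closure of \(D\) in \(\R^d\cup\{\infty\}\).
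\end{proposition}

\begin{proof}
As \(\delta\) is \(1\)-Lipschitz,
\begin{equation}\label{eq:balls}
\B\big(x,(1-e^{-r/100})\delta(x)\big)\subseteq B(x,r)\subseteq\B\big(x,(e^{r/100}-1)\delta(x)\big).
\end{equation}
Curves which approach \(\partial D\cup\{\infty\}\) have infinite \(\rho\)-length. So \((D,\rho)\) is complete, and by the Hopf--Rinow theorem it is geodesic with compact closed balls. The condition on sequences in (S3) follows from \eqref{eq:balls}.

Fix \(x\) and rescale space and time so that \(\delta(x)=100\). Both classes are invariant under this scaling. On \(B(x,10)\), the metric \(\rho\) and the new clock are comparable to the Euclidean metric and the old clock, and the drift is bounded. For Euclidean balls, (S2)(a) is the Harnack inequality of Moser or Krylov--Safonov \cite[Theorem 8.20, Corollary 9.25]{GT}. In class (D), the estimates for hitting and exit times follow from the Gaussian bounds and the lower bound for the killed kernel \cite{FS}. In class (N) they follow from It\^o's formula and the support theorem \cite[Chapter I]{Ba}. Chains of small Euclidean balls along geodesics transfer (a) and (b) to \(\rho\)-balls.

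Finally, before time \(\theta\) the path successively leaves infinitely many \(\rho\)-balls of radius \(\frac18\). By (S2) this takes infinite time in the new clock, which gives (S1).
\end{proof}

\begin{proposition}
There is a constant \(C=C(d,\nu,\varpi)\) such that
\[
\fe(x)\triangleq\min\Big(1,\ C\esssup_{\B(x,\delta(x)/20)}\fd\Big)
\]
is a discrepancy bound. It satisfies \eqref{eq:frho}.
\end{proposition}

\begin{proof}
The last claim follows from \eqref{eq:balls}. For the first, rescale so that \(x=0\) and \(\delta(x)=100\). Then \(B(x,2)\subseteq\B(0,2.1)\) and \(\B(0,2.9)\subseteq B(x,3)\). Set \(U\triangleq\B(0,2.5)\) and \(\epsilon\triangleq\esssup_{\B(0,5)}\fd\). Let \(u\) be \(Q\)-harmonic on \(B(x,3)\) with \(0\le u\le1\). By symmetry, it suffices to find a \(P\)-harmonic \(w\) with \(|u-w|\le C\epsilon\) on \(\B(0,2.1)\).

In class (N), the interior estimate \cite[Theorem 9.11]{GT} gives \(\|u\|_{W^{2,d}(U)}\le C\). Hence
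\[
\|Lu\|_{L^d(U)}=\|(L-\tilde L)u\|_{L^d(U)}\le C\epsilon .
\]
Let \(w\) solve \(Lw=0\) in \(U\) with \(w=u\) on \(\partial U\). Aleksandrov's maximum principle \cite[Theorem 9.1]{GT} yields \(|u-w|\le C\epsilon\).

In class (D) we use Campanato's iteration. Fix \(y\in\B(0,2.1)\), and set \(U_0\triangleq U\) and \(U_k\triangleq\B(y,2^{-k}/5)\) for \(k\ge1\). Let \(w_k\) solve \(Lw_k=0\) in \(U_k\) with \(w_k-u\in W^{1,2}_0(U_k)\), and put \(w\triangleq w_0\). Testing the equations for \(w_k\) and \(u\) with \(w_k-u\) gives
\[
\|\nabla(w_k-u)\|_{L^2(U_k)}\le C\epsilon\|\nabla u\|_{L^2(U_k)}.
\]
By the De Giorgi--Nash theorem, \(u\) is H\"older continuous with an exponent \(\vartheta=\vartheta(d,\nu)>0\). With the inequalities of Poincar\'e and Caccioppoli we obtain
\[
\Big(\frac1{|U_k|}\int_{U_k}|w_k-u|^2\Big)^{1/2}\le C\epsilon\,2^{-k\vartheta}.
\]
The difference \(w_k-w_{k+1}\) solves the equation for \(L\) in \(U_{k+1}\). Local boundedness of solutions \cite[Theorem 8.17]{GT} therefore gives \(|w_k(y)-w_{k+1}(y)|\le C\epsilon2^{-k\vartheta}\). By the maximum principle and the continuity of \(u\), we have \(w_k(y)\to u(y)\). Summing over \(k\) gives \(|w(y)-u(y)|\le C\epsilon\).
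\end{proof}

\end{document}
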